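\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\op}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Exponential mixing with singular or degenerate noise]{Exponential mixing for dissipative PDEs with bounded singular or degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a criterion of exponential mixing for $C^1$-smooth systems driven by a bounded noise. The noise need not have a density, and the linearised system need be controllable only with positive probability. The criterion gives an exponential rate in a problem left open by Kuksin, Nersesyan and Shirikyan. It also applies to the 2D Navier--Stokes system with frequent random kicks in four Fourier modes.
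\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper deals with randomly forced evolution equations
\[
\partial_t u+\mathcal Lu+F(u)=\eta(t),\qquad u(t)\in H,
\]
where $H$ is a Hilbert space, $\mathcal L$ is a linear operator and $F$ is a nonlinearity. The restrictions $\eta_k$ of the force to consecutive time intervals of a fixed length are bounded i.i.d.\ random elements of a space $E$. So the values of a solution at the ends of these intervals form a Markov chain
\begin{equation}\label{RDS}
u_k=S(u_{k-1},\eta_k),\qquad k\ge1 .
\end{equation}
The question is whether the laws $\D(u_k)$ converge exponentially fast to a measure that does not depend on $u_0$. See \cite{KS} for the background.

Kuksin and Zhang \cite[Theorem 1.5]{KZ} proved that they do if

a) $S$ is a $C^2$-smooth map to a space compactly embedded in $H$;

b) $\eta_k=\sum b_i\xi_{ik}e_i$, where $b_i\neq0$ and the $\xi_{ik}$ are independent and have Lipschitz densities;

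c) the system is dissipative, and without the force it contracts to the origin;

d) the operator $D_\eta S(u,\eta)$ has dense image for all $u$ and $\eta$.

\noindent
Kuksin, Nersesyan and Shirikyan \cite{KNS1} need d) only almost surely, when $S$ is analytic in $\eta$. Chen, Xiang and Zhang \cite{CXZ} also work with the almost sure form of d). They do not assume analyticity, and they replace the smoothing in a) by asymptotic compactness. In \cite{KNS2} the contraction in c) is relaxed to approximate controllability to a point. The result there is mixing without a rate, and the rate is posed as an open problem. (An exponential rate is known under a stronger hypothesis of local stabilisability \cite{Sh2}.) All of \cite{KZ,KNS1,KNS2,CXZ} assume b). Their proofs correct the noise by a small shift and estimate the effect of the shift in total variation, which is not possible for a general singular law.

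We weaken all four conditions. Assume that \eqref{RDS} has a compact invariant set $X$ and that

\smallskip
{\it (B1) $S$ is $C^1$-smooth;

(B2) the law of the noise is diffuse along some vectors $e_i$, that is, for every small $r$ it can be coupled with itself at a distance of order $r$ in the direction $e_i$;

(B3) the part of the linearised dynamics that cannot be compensated by controls from the span of the $e_i$ has a negative Lyapunov exponent.}
\smallskip

\noindent
Condition (B2) allows any densities, and it also allows Cantor laws. Under a), condition (B3) holds as soon as the density in d) has \emph{positive probability} for each $u$. Theorem~\ref{t_main} in Section~1 gives the following result:

\medskip\noindent
{\it the chain in $X$ is exponentially mixing if and only if any two points of $X$ can be brought arbitrarily close to each other by controls from the support of the noise. In this case the Markov operator has a spectral gap in a space of H\"older functions.}
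\medskip

This contains the mixing on a compact invariant set proved in \cite{KZ,KNS1,KNS2,CXZ}, and it solves the problem from \cite{KNS2}. If the noise has densities and the image is almost surely dense, we show in addition that the Markov operator is compact in the space of Lipschitz functions (Theorem~\ref{t_lip}).

Condition (B3) can hold when $E$ is finite-dimensional, so that d) fails everywhere. In Section~2 we use this for the 2D Navier--Stokes system with kicks in four Fourier modes. For a white noise in these modes the ergodicity is due to Hairer and Mattingly \cite{HM}; see \cite{PZZ} for a class of pure jump noises. It is noted in \cite{KZ} that attempts to extend the result of \cite{HM} to kick forces had failed, and we know of no later result of this kind. We prove exponential mixing for every viscosity and every rate of energy input, provided that the kicks are frequent enough.

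One may hope for more. In finite dimension, surjectivity of $D_\eta S$ at a single accessible point is enough \cite{Sh1}. One may also hope that only the support of the noise matters. In the Appendix we disprove both statements in the present setting, and we show that the threshold zero in (B3) is exact. We do not claim that (B2) is necessary, and degenerate kicks with an arbitrary period remain an open problem. Unbounded noises and the dependent noises of \cite{KS25,GK} are not treated.

The main new step is a local contraction estimate in which the noise is never shifted. We run the system for $n$ steps and freeze the noise down to a scale proportional to the distance between the initial points. What remains is, to first order, a sum of independent vectors. We show that its law is smooth at all the relevant scales simultaneously.

Several ingredients are borrowed. Compensation of the linearised dynamics by the noise goes back to \cite{HM,KNS1}. For Gaussian noises, a residual with negative mean logarithm appears in \cite{LLL}, and compensation on an event of positive probability appears in \cite{LiLL}; see also \cite{LL}. Without compensation, the passage from a negative exponent to a spectral gap for a small H\"older exponent is well known, see \cite{BM}. We use Bernoulli decompositions of random variables, cf.\ \cite{AGKW}, and the principle that repeated convolution smooths a measure scale by scale, cf.\ \cite{Ho,Ki}. The step from local to global contraction is the weak Harris argument of \cite{HMS}.

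\medskip\noindent
{\it Notation.} Constants $C$ may change from line to line. We write $\D(\xi)$ for the law of $\xi$, $\lan g,\mu\ran$ for $\int g\,d\mu$, and $\|\cdot\|_{var}$ for the total variation norm of a signed measure. For a function $g$ on a subset of $H$, $[g]_\alpha$ is its H\"older constant of order $\alpha$, $\|g\|_\alpha=\|g\|_\infty+[g]_\alpha$ and $\Lip (g)=[g]_1$. Such functions are extended to $H$ with the same $\|g\|_\infty$ and $[g]_\alpha$. The Lipschitz-dual distance $\|\mu-\mu'\|_L^*$ is the supremum of $|\lan g,\mu-\mu'\ran|$ over all $g$ with $\|g\|_\infty\le1$ and $\Lip(g)\le1$. The inverse Fourier transform of $\Psi$ is $\check\Psi$.

\section{Mixing for Markov chains with diffuse noise}

\subsection{Settings and assumptions}
Let $H$ be a separable real Hilbert space and $E$ a separable Banach space. The $\eta_k$ in \eqref{RDS} are i.i.d., and their law $\ell$ has a compact support $\K\subset E$. For $\eta=(\eta_1,\dots,\eta_n)$ we denote by $S_n(u,\eta)$ the state at time $n$ of the trajectory with $u_0=u$. The transition function is $P_n(u,\cdot)$, and the Markov operators are $\op_ng(u)=\E\, g(S_n(u,\eta))$.

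\begin{itemize}
\item[(A1)] (\textbf{Regularity}). {\it There is a compact set $X\subset H$ such that $S$ is a $C^1$-smooth map from a neighbourhood of $X\times\K$ to $H$, and $S(X\times\K)\subset X$.}
\end{itemize}
Then $S$ is Lipschitz on $X\times\K$. By compactness, the remainder in the first-order Taylor formula for $S_n$ at points of $X\times\K^n$ is uniformly $o(\cdot)$ of the increment.

We say that $\ell$ is \emph{diffuse along} a vector $e\ne0$ if for any $\eps>0$ there are $c,r_0>0$ with the following property. For every $r\in(0,r_0)$ there exist random variables $\eta,\eta'$, both with the law $\ell$, such that
\begin{equation}\label{diffuse}
\eta'-\eta=te,\quad t\in\R,\qquad \PP(cr\le|t|\le r)\ge1-\eps .
\end{equation}

\begin{itemize}
\item[(H1)] (\textbf{Diffuseness}). {\it The measure $\ell$ is diffuse along each vector of a finite or infinite linearly independent sequence $e_1,e_2,\dots$ in $E$.}
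\end{itemize}
If $\eta_k=\sum b_i\xi_{ik}e_i$ with $b_i\ne0$ and independent $\xi_{ik}$, then (H1) holds when each $\xi_{ik}$ has a diffuse law on $\R$.

\begin{example}\label{e_diff}
1) Call $\ell$ \emph{continuous along} $e$ if $\|\ell(\cdot-te)-\ell\|_{var}\to0$ as $t\to0$. This holds along $e_i$ for a series as above if $\xi_{ik}$ has a density. Such a measure is diffuse along $e$. Indeed, take $f\in E^*$ with $f(e)=1$ and cut $E$ into the slabs $\{jr\le f<(j+1)r\}$. Let $T$ exchange the two halves of each slab by the shifts $\pm re/2$. The measure $\ell\wedge T_*\ell$ is $T$-invariant, and its mass tends to $1$ as $r\to0$. Put $\eta'=T\eta$ on this part of $\ell$ and $\eta'=\eta$ on the rest.

2) Let $\xi=\sum_{j\ge1}a_j\vartheta^j$, where $0<\vartheta<1$ and the $a_j$ are non-constant i.i.d.\ digits with finitely many values. This class includes Cantor laws. Fix two values $a\neq a'$ of the digits. Among $l$ consecutive disjoint pairs of digits, starting from the position $m$, transpose the first pair that equals $(a,a')$ or $(a',a)$. This preserves the law of $\xi$. Outside an event whose probability is exponentially small in $l$, it moves $\xi$ by a distance between $C^{-1}\vartheta^{m+2l}$ and $C\vartheta^m$. So $\D(\xi)$ is diffuse.
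\end{example}

\begin{itemize}
\item[(H2)] (\textbf{Approachability}). {\it For any $u,u'\in X$ and $\eps>0$ there are $k\ge1$ and $\zeta,\zeta'\in\K^k$ such that $\|S_k(u,\zeta)-S_k(u',\zeta')\|<\eps$.}
\end{itemize}

To state the last assumption, take $u\in X$ and $\eta\in\K^n$, and set
\[
J=D_uS_n(u,\eta),\qquad w_{ji}=D_{\eta_j}S_n(u,\eta)e_i,\quad 1\le j\le n .
\]
Let $q_n(u,\eta)$ be the infimum of the numbers $q>0$ such that, for some integer $M$,
\begin{equation}\label{obs}
\|J^*\varphi\|\le q\|\varphi\|+M\sum_{j\le n}\sum_{i\le M}|\lan\varphi,w_{ji}\ran|\qquad\forall\,\varphi\in H .
\end{equation}
If there are fewer than $M$ vectors $e_i$, the missing terms are omitted. By the separation theorem, \eqref{obs} is equivalent to the following property:
\begin{equation}\label{primal}
\text{if $\|v\|\le1$, then }\ \Big\|Jv+\sum_{j\le n}\sum_{i\le M}t_{ji}w_{ji}\Big\|\le q\ \text{ for some }|t_{ji}|\le M .
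\end{equation}
So $q_n$ is the size of the part of $J$ that the noise cannot compensate. Clearly $q_n\le\|J\|$. Applying \eqref{obs} twice, we get
\begin{equation}\label{submult}
q_{n+m}(u,(\eta,\eta'))\le q_n(u,\eta)\,q_m(S_n(u,\eta),\eta').
\end{equation}
Let $p_{n,M}(u,\eta)$ be the least $q\ge1/M$ for which \eqref{obs} holds with a given $M$. These functions are continuous, and they decrease to $q_n$ as $M\to\infty$. In particular $q_n$ is measurable.

\begin{itemize}
\item[(H3)] (\textbf{Non-degeneracy}). {\it For every stationary measure $\mu$ on $X$ there is $n\ge1$ such that}
\[
\int_X\E\log q_n(u,\eta)\,\mu(du)\in[-\infty,0).
\]
\end{itemize}

Suppose that the $w_{ji}$ span a dense subspace and that $J=J'+J''$ with a compact $J'$. Approximating a finite net in the $J'$-image of the unit ball by combinations of the $w_{ji}$, we see from \eqref{primal} that $q_n\le\|J''\|$. Hence (H3) holds with $n=1$ in the setting of \cite{CXZ}, where almost surely the image is dense and $\|J''\|\le\text{const}<1$. It also follows from

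\begin{itemize}
\item[(H3$'$)] {\it The operators $D_uS(u,\eta)$ are compact. For each $u\in X$ there is $n$ such that the vectors $w_{ji}$ span a dense subspace of $H$ with positive probability.}
\end{itemize}
Indeed, the sets $\{u:\PP(q_n(u,\eta)=0)>0\}$, $n\ge1$, then cover $X$. One of them has positive $\mu$-measure, and for this $n$ the integral in (H3) equals $-\infty$.

\subsection{Main results}

\begin{thm}\label{t_main}
Assume (A1), (H1) and (H3). Then the following properties are equivalent.

(i) Condition (H2) holds.

(ii) For all $u\in X$ the measures $P_k(u,\cdot)$ converge weakly to one and the same limit.

(iii) There is a unique stationary measure $\mu$ on $X$, and there are $\alpha,\kappa\in(0,1)$ and $C>0$ such that
\begin{equation}\label{gap}
\|\op_kg-\lan g,\mu\ran\|_\alpha\le C\kappa^k\|g\|_\alpha\qquad\forall\,g\in C^\alpha(X),\ k\ge0 .
\end{equation}
In particular, (H2) implies that $\|P_k(u,\cdot)-\mu\|_L^*\le C\kappa^k$ for all $u\in X$.
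\end{thm}

The next statement is for a system in the whole space, as in \cite[Theorem 1.5]{KZ}. Here the rate does not depend on the size of the initial data.

\begin{coro}\label{c_main}
Let $S:H\times E\to H$ be $C^1$-smooth and take bounded sets to relatively compact sets. Assume that (H1) holds, that $0\in\K$, and that for some $\gamma\in(0,1)$ and $\beta>0$
\begin{equation}\label{diss}
\|S(u,\eta)\|\le\gamma\|u\|+\beta,\qquad\|S(u,0)\|\le\gamma\|u\|\qquad\forall\,u\in H,\ \eta\in\K .
\end{equation}
Let $B=\{\|u\|\le2\beta/(1-\gamma)\}$, and let $X$ be the closure of $S(B\times\K)$. Assume (H3). For this it suffices that for each $u\in X$ the vectors $D_\eta S(u,\eta)e_i$ span a dense subspace with positive probability. Then there is a unique stationary measure $\mu$ on $H$, and for some $C>0$ and $\kappa\in(0,1)$
\begin{equation}\label{global}
\|P_k(u,\cdot)-\mu\|_L^*\le C(1+\|u\|)\kappa^k\qquad\forall\,u\in H,\ k\ge0 .
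\end{equation}
\end{coro}

\begin{proof}
The set $X\subset B$ is compact and invariant, and zero controls give (H2). The derivative of a compact map is a compact operator, so the sufficient condition in the statement implies (H3$'$). By \eqref{diss}, a trajectory issued from $u$ lies in $X$ from a non-random time $k_0\le C\log(2+\|u\|)$ on. By Theorem~\ref{t_main}, the left side of \eqref{global} is at most $C\kappa^{k-k_0}$. Moving $\kappa$ closer to $1$, we get \eqref{global}. Integration in $u$ shows that $\D(u_k)$ converges weakly to $\mu$ for any initial law, so $\mu$ is unique.
\end{proof}

Under a)--d), the distance between $P_k(u,\cdot)$ and $P_k(u',\cdot)$ is bounded in \cite[Theorem 1.3]{KZ} by $C\kappa^k\|u-u'\|$. This finer estimate also needs no regularity of the densities.

\begin{thm}\label{t_lip}
Assume (A1). Let $\ell$ be continuous along each $e_i$, and for each $u\in X$ let $q_1(u,\eta)=0$ almost surely. Then $\op_1$ is a compact operator in the space of Lipschitz functions on $X$. If (H2) holds as well, then \eqref{gap} is true with $\alpha=1$.
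\end{thm}

\subsection{Main lemma and proof of Theorem \ref{t_main}}

\begin{lem}\label{l_main}
Under (A1), (H1) and (H3) there are $n\ge1$, $\alpha\in(0,1)$ and $d_0>0$ such that
\[
|\op_ng(u)-\op_ng(u')|\le\tfrac12[g]_\alpha\|u-u'\|^\alpha
\]
for all $g\in C^\alpha(X)$ and all $u,u'\in X$ with $\|u-u'\|\le d_0$.
\end{lem}

We postpone the proof to Section~\ref{s_proof}.

\begin{proof}[Proof of Theorem \ref{t_main}]
Clearly (iii) implies (ii). Assume (ii), and take a small open ball centred at a point of the support of the limit. For large $k$ both $P_k(u,\cdot)$ and $P_k(u',\cdot)$ charge this ball, which gives (i).

Assume (i). Put $\varrho(u,u')=1\wedge(\|u-u'\|/d_0)^\alpha$, and let $\mathcal G$ be the set of functions that are $1$-Lipschitz for the metric $\varrho$. By Lemma~\ref{l_main}, $\op_n\mathcal G\subset\mathcal G$. So the functions
\[
\Delta_k(u,u')=\sup_{g\in\mathcal G}|\op_{kn}g(u)-\op_{kn}g(u')|,\qquad k\ge1,
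\]
do not increase with $k$. They are pseudometrics bounded by $\varrho$, hence continuous. By the lemma, $\Delta_k\le\varrho/2$ when $\|u-u'\|\le d_0$.

In (H2) we may take the time to be a multiple of $n$, since $S$ is Lipschitz and both controls can be prolonged by the same elements of $\K$. So for any $u,u'$ there is $k$ such that two independent trajectories issued from these points satisfy $\varrho(u_{kn},u'_{kn})<1$ with positive probability. Then $\Delta_k(u,u')\le\E\varrho(u_{kn},u_{kn}')<1$. The open sets $\{\Delta_k<1\}$ increase and cover the compact set $X\times X$. Therefore $\max\Delta_k<1$ for some $k$, and $\Delta_k\le\kappa_1\varrho$ with $\kappa_1<1$. This means that $\op_{kn}\mathcal G\subset\kappa_1\mathcal G$.

The metric $\varrho$ is equivalent to $\|u-u'\|^\alpha$ on $X$, and $\op_1$ is bounded in $C^\alpha(X)$. By iteration, $[\op_jg]_\alpha\le C\kappa^j[g]_\alpha$ for all $j$. A stationary measure $\mu$ exists by the Bogolyubov--Krylov argument. Since $\lan\op_jg,\mu\ran=\lan g,\mu\ran$, we obtain \eqref{gap}, and with it the uniqueness.
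\end{proof}

\subsection{Two auxiliary results}
First we make (H3) uniform. The argument is the usual one for semi-uniform subadditive theorems, cf.\ \cite{SS}.

\begin{lem}\label{l_unif}
Under (A1) and (H3) there are $T$ and $M$ such that $\max_{u\in X}\E\log p_{T,M}(u,\eta)<0$.
\end{lem}

\begin{proof}
Let $a_n(u)=\E\log q_n(u,\eta)$. Then $a_n\le Cn$, and $a_{n+m}\le a_n+\op_na_m$ by \eqref{submult}. Suppose that for every $T$ there is $v_T\in X$ with $a_T(v_T)\ge0$. Along a subsequence, the measures $T^{-1}\sum_{j<T}P_j(v_T,\cdot)$ converge to a stationary measure $\mu$.

Fix $m$. For $i=0,\dots,m-1$, split $[0,T]$ into an interval of length $i$, intervals of length $m$, and a remainder shorter than $m$. Summing the resulting inequalities over $i$, we get
\[
0\le m\,a_T(v_T)\le\sum_{j=0}^{T-m}\op_ja_m(v_T)+2Cm^2 .
\]
Replace $a_m$ by its continuous majorant $\E\log p_{m,M}$ and divide by $T$. Let $T\to\infty$ along the subsequence, and then $M\to\infty$. This gives $\lan a_m,\mu\ran\ge0$ for all $m$, contrary to (H3).

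So $a_T<0$ on $X$ for some $T$. The open sets $\{u:\E\log p_{T,M}(u,\eta)<0\}$ increase with $M$ and cover $X$. Hence one of them equals $X$.
\end{proof}

The second result replaces the shift of the noise. In each Euclidean space $Y$ we fix a Schwartz probability density $\Gamma$, depending only on $\dim Y$, whose Fourier transform is supported in the unit ball. For instance, take the normalised square of a real Schwartz function with spectrum in the ball of radius $1/2$. We denote the standard basis of $\R^M$ by $\iota_1,\dots,\iota_M$.

\begin{lem}\label{l_sum}
Fix $k,M,C_0$ and $c\in(0,1)$. Let $\dim Y\le k$, $n\ge2$ and $m\le n$. Let $x_1,\dots,x_m$ be independent random vectors in $[0,1]^M$, and let $W_{ji},\delta\in Y$ have norms at most $e^{C_0n}$. Put
\[
Z=\sum_{j\le m}\sum_{i\le M}x_{ji}W_{ji},\qquad\Theta=\{\theta\in Y:\ |\theta|\le1,\ |\lan\theta,\delta\ran|\ge1/n\}.
\]
Assume that for every $\theta\in\Theta$ at least $cn$ indices $j$ have the following property. For some $i$, the vector $x_j$ is distributed as $y+\sigma t\iota_i$, where $t\ge0$, $\sigma$ is a symmetric sign independent of $(y,t)$, and
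\begin{equation}\label{bern}
t\,|\lan\theta,W_{ji}\ran|\le\tfrac12\ \text{ a.s.},\qquad\PP\big(t\,|\lan\theta,W_{ji}\ran|\ge c\big)\ge\tfrac12 .
\end{equation}
Then the function $f=\Gamma*(\D(Z+\delta)-\D(Z))$ satisfies $\|f\|_{L^1}\le C/n$, where $C=C(k,M,C_0,c)$.
\end{lem}

\begin{proof}
{\it Step 1: frequencies outside $\Theta$.} Fix $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $\varkappa$ be the image of the measure $\check\chi(s)\,ds$ under the map $s\mapsto ns\delta$. Its Fourier transform is $\chi(n\lan\theta,\delta\ran)$. Shifting $\varkappa$ by $\delta$ amounts to shifting $\check\chi$ by $1/n$, so $\|\varkappa*f\|_{L^1}\le C/n$.

The difference $f-\varkappa*f$ is the convolution of $\D(Z)$ with a function whose $L^1$-norm is at most $C$ and whose spectrum lies in $\Theta$. So it suffices to find at most $n^C$ functions $\Psi_Q\in C_0^\infty(Y)$ such that
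\begin{equation}\label{piece}
\sum_Q\Psi_Q=1\ \text{ on }\Theta,\qquad\|\check\Psi_Q*\D(Z)\|_{L^1}\le n^Ce^{-n/C}.
\end{equation}

{\it Step 2: a partition of unity.} Let $\mathcal W$ consist of the non-zero vectors $W_{ji}$ and an orthonormal basis of $Y$. Put $s_l=c\,(1.1^l-1)$, and take $l_0\le Cn$ such that $s_{l_0}$ exceeds the norms of all $w\in\mathcal W$. Consider the hyperplanes
\[
\lan\theta,w\ran=\pm s_l,\qquad w\in\mathcal W,\quad 0\le l\le l_0 .
\]
There are at most $Cn^2$ of them. Since $\dim Y\le k$, they cut $Y$ into at most $n^C$ closed convex cells. Keep the cells $Q$ that meet $\Theta$, and order them in any way. In each of them choose $\theta_Q\in Q\cap\Theta$, and define
\[
|\theta|_Q=\max_{w\in\mathcal W}\frac{|\lan\theta,w\ran|}{c+|\lan\theta_Q,w\ran|},\qquad
\chi_Q(\theta)=\prod_{w\in\mathcal W}\chi\Big(\frac{10\,\lan\theta-\theta_Q,w\ran}{c+|\lan\theta_Q,w\ran|}\Big).
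\]
Since $s_{l+1}-s_l=(c+s_l)/10$, we have $\chi_Q=1$ on $Q$. On the support of $\chi_Q$ we have $|\theta-\theta_Q|_Q\le1/5$. So the ratios $(c+|\lan\theta,w\ran|)/(c+|\lan\theta_Q,w\ran|)$ lie in $[4/5,6/5]$ there. It follows that $|\cdot|_{Q'}\le\frac32|\cdot|_Q$ whenever the supports of $\chi_Q$ and $\chi_{Q'}$ intersect.

Put $\Psi_Q=\chi_Q\prod_{Q'<Q}(1-\chi_{Q'})$. Then $\sum\Psi_Q=1$ on $\Theta$. By the Leibniz rule, the derivatives of $\Psi_Q$ of order at most $k+1$ along $|\cdot|_Q$-unit vectors are bounded by $n^C$.

{\it Step 3: the estimate for one cell.} Apply the assumption with $\theta=\theta_Q$. Let $I$ be the resulting set of indices $j$, and let $w_j$, $j\in I$, be the corresponding vectors $W_{ji}$. Then $Z$ is distributed as $Z'+\sum_{j\in I}\sigma_jt_jw_j$, where the $t_j$ are independent and the signs $\sigma_j$ are independent of each other, of $Z'$ and of all the $t_j$. Conditioning on $Z'$ and the $t_j$, we get
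\[
\|\check\Psi_Q*\D(Z)\|_{L^1}\le\E\|\check a\|_{L^1},\qquad a(\theta)=\Psi_Q(\theta)\prod_{j\in I}\cos(t_j\lan\theta,w_j\ran).
\]
Let $h_j=|\lan\theta_Q,w_j\ran|$. Since $x_j\in[0,1]^M$, we have $t_j\le1$, and so $h_j\ge c$ by \eqref{bern}. Therefore
\[
t_j|\lan\theta,w_j\ran|\le2t_jh_j|\theta|_Q\le|\theta|_Q\qquad\forall\,\theta\in Y .
\]
Also, $|\lan\theta,w_j\ran|\in[\frac35h_j,\frac75h_j]$ on the support of $\Psi_Q$. If $t_jh_j\ge c$, then the argument of the $j$-th cosine has modulus in $[c/2,1]$ on this support. Let $N$ be the number of such $j$. The derivatives of $a$ of order at most $k+1$ along $|\cdot|_Q$-unit vectors are then bounded by $n^C(\cos\frac c2)^{N-k-1}$.

The norm $\|\check a\|_{L^1}$ does not change under linear changes of the variable $\theta$. By John's theorem we may thus assume that $|\cdot|_Q$ is within a factor $\sqrt k$ of the Euclidean norm. The support of $a$ lies in a $|\cdot|_Q$-ball of radius $1/5$. Integrating by parts $k+1$ times, we find that $\|\check a\|_{L^1}\le n^C(\cos\frac c2)^N$. Finally, by \eqref{bern} and the independence,
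\[
\E(\cos\tfrac c2)^N\le\big(\tfrac12+\tfrac12\cos\tfrac c2\big)^{cn}.
\]
This proves \eqref{piece}.
\end{proof}

\subsection{Proof of the main lemma}\label{s_proof}
Take $T$ from Lemma~\ref{l_unif}. Replace $S$ by $S_T$ and $\ell$ by $\ell^{\otimes T}$. The latter measure is diffuse along each $e_i$ placed in any of the $T$ factors. After a change of notation we are in the following situation. The measure $\ell$ is diffuse along linearly independent vectors $e_1,\dots,e_M$. There are $\lambda\in(0,1]$, a number $L=e^A$ with an integer $A\ge1$, and a continuous function $p:X\times\K\to[L^{-1},L]$ such that, for $J=D_uS(u,\eta)$ and $b_i=D_\eta S(u,\eta)e_i$,
\begin{equation}\label{setup}
\|J\|,\|b_i\|\le L,\qquad\|J^*\varphi\|\le p\|\varphi\|+L\max_{i\le M}|\lan\varphi,b_i\ran|,\qquad\E\log p(u,\eta)\le-\lambda .
\end{equation}
We also assume that $S(\cdot,\eta)$ is $L$-Lipschitz on $X$. Set
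\[
\tau=\frac{\lambda^2}{96A},\qquad m=\Big\lfloor\Big(1-\frac\lambda{8A}\Big)n\Big\rfloor,\qquad R=e^{2\tau n},\qquad\alpha=\frac{\log16}{\tau n}.
\]
We will take $n$ large and then $d_0=d_0(n)$ small. The constants $C,c_0,c_1,c,k$ below do not depend on $n$, $u$, $u'$. Fix $u,u'\in X$ with $0<d=\|u-u'\|\le d_0$, and put $v=(u'-u)/d$.

\smallskip
{\it Step 1: typical trajectories.} For $\eta\in\K^n$, let $J_j,b_{ji},p_j$ be the objects from \eqref{setup} at the point $(u_{j-1},\eta_j)$ of the trajectory issued from $u$. Put $J_{j,n}=J_n\cdots J_{j+1}$, with $J_{n,n}$ the identity, so that $w_{ji}=J_{j,n}b_{ji}$. Let $\Omega_1$ be the set of $\eta$ such that
\begin{equation}\label{typ}
\sum_{a<j\le b}\log p_j\le-\lambda(b-a)+\tau n/4\qquad\text{for all }0\le a\le b\le n .
\end{equation}
The variables $\log p_j$ are bounded, and their conditional means given the past are at most $-\lambda$. By the maximal inequality for martingales, $\PP(\Omega_1^c)\le C/n$. In Steps 2 and 3 the sequence $\eta\in\Omega_1$ is fixed.

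\smallskip
{\it Step 2: reduction to a bounded dimension.} We claim that there is an orthogonal projection $\Pi$ onto a subspace $Y\subset H$ such that
\begin{equation}\label{proj}
\dim Y\le k,\qquad\|(1-\Pi)J_{j,n}\|\le e^{-4\tau n}\quad\text{for }0\le j\le m .
\end{equation}
Let $s_l(J)$ be the distance from $J$ to the operators of rank less than $l$. The norm of the $l$-th exterior power of $J$ equals $s_1(J)\cdots s_l(J)$, see \cite[Chapter V]{Te}. By \eqref{setup}, $\|J_j^*\varphi\|\le p_j\|\varphi\|$ on a subspace of codimension at most $M$, so $s_{M+1}(J_j)\le p_j$. Fix $l\ge4AM/\lambda$. For $a\le m$ we have
\[
s_l(J_{a,n})^l\le\prod_{j>a}L^Mp_j^{\,l-M}\le\prod_{j>a}L^{2M}p_j^{\,l}.
\]
Together with \eqref{typ} this gives
\[
s_l(J_{a,n})\le e^{-\lambda(n-a)/2+\tau n/4}\le e^{-6\tau n+\tau n/4}.
\]
So $J_{a,n}$ is within $2e^{-6\tau n+\tau n/4}$ of an operator with range in a subspace $Y_a$ of dimension less than $l$.

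Let $n'=\lfloor\tau n/A\rfloor$, and let $Y$ be the sum of the spaces $Y_a$ over the non-negative $a\in\{m,m-n',m-2n',\dots\}$. The number of these $a$ is bounded independently of $n$. For any $j\le m$ one of them lies in $[j,j+n']$, and $J_{j,n}$ is the product of $J_{a,n}$ and an operator of norm at most $L^{n'}\le e^{\tau n}$. This proves \eqref{proj} for large $n$.

\smallskip
{\it Step 3: the noise is often visible.} Let $|\theta|\le1$ and $\varphi_j=e^{\tau n}J_{j,n}^*\theta$, so that $\varphi_{j-1}=J_j^*\varphi_j$. Suppose that $\|\varphi_0\|\ge1/n$. Put $c_0=\lambda/(2L^2)$ and $c_1=\tau/(4A)$. We claim that at least $c_1n$ indices $j\in[1,m]$ satisfy
\begin{equation}\label{active}
\max_i|\lan\varphi_j,b_{ji}\ran|\ge c_0\|\varphi_j\|,\qquad\|\varphi_j\|\ge e^{-\tau n}.
\end{equation}
Let $j_1$ be the first $j\in[1,m]$ with $\|\varphi_j\|<e^{-\tau n}$, and let $j_1=m$ if there is none. In both cases
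\[
\|\varphi_{j_1}\|e^{-\lambda j_1/2}\le e^{-\tau n}.
\]
In the second case this follows, for large $n$, from $\|\varphi_m\|\le L^{n-m}e^{\tau n}$ and the choice of $m$ and $\tau$.

If the first inequality in \eqref{active} fails, then $\|\varphi_{j-1}\|\le p_je^{\lambda/2}\|\varphi_j\|$ by \eqref{setup}. In any case $\|\varphi_{j-1}\|\le L^2p_j\|\varphi_j\|$. Let $N$ be the number of $j\in[1,j_1]$ for which that inequality holds. By \eqref{typ},
\[
n^{-1}\le\|\varphi_0\|\le\|\varphi_{j_1}\|\,e^{-\lambda j_1/2+\tau n/4+2AN}\le e^{-3\tau n/4+2AN}.
\]
So $N\ge c_1n+1$ for large $n$. The second inequality in \eqref{active} holds for $1\le j<j_1$, and the claim follows.

Define the \emph{levels} $l_j=\lfloor\log(\|\varphi_j\|\vee e^{-\tau n})\rfloor$, $1\le j\le m$. They satisfy
\begin{equation}\label{adm}
l_j\in[-\tau n-1,(A+\tau)n]\cap\Z,\qquad l_j\ge l_{j-1}-A .
\end{equation}
For any sequence with these properties, $l_j+Aj$ is non-decreasing and takes values in a fixed interval of length at most $(2A+1)n$. So there are at most $e^{Cn}$ such sequences.

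\smallskip
{\it Step 4: freezing the coarse part of the noise.} Choose a closed complement of the span of $e_1,\dots,e_M$ in $E$, and write $\eta_j=\eta_j^\perp+\sum_{i\le M}\eta_{ji}e_i$. Let $U_1,\dots,U_m$ be uniform in $[0,1)^M$, independent of each other and of the noise. For $j\le m$ define $z_j\in\Z^M$ and $x_j\in[0,1)^M$ by
\[
(Rd)^{-1}(\eta_{j1},\dots,\eta_{jM})+U_j=z_j+x_j .
\]
The \emph{coarse part} of $\eta_j$ is $\bar\eta_j=(U_j,z_j,\eta_j^\perp)$ if $j\le m$, and $\bar\eta_j=\eta_j$ if $j>m$. Given $\bar\eta=(\bar\eta_1,\dots,\bar\eta_n)$, the vectors $x_j$ are independent. For $j\le m$, the vector $\eta_j$ is the sum of $Rd\sum_ix_{ji}e_i$ and a function of $\bar\eta_j$.

Let $\eps>0$ be a small constant, and let $c,r_0$ correspond to it in \eqref{diffuse} for all of $e_1,\dots,e_M$. For an integer $l$ in the range \eqref{adm} put $r_l=de^{-l}/(3L)$. Then $r_l<r_0$ if $d_0$ is small, and $r_l/(Rd)\le e^{-\tau n}\le\eps$ if $n$ is large.

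Fix $j\le m$, $l$ and $i$. Take a coupling $(\eta_j,\eta_j')$ as in \eqref{diffuse}, with $e=e_i$ and $r=r_l$, independent of $U_j$. By symmetrising it, we may assume that it is exchangeable. Redefine $\eta_j'=\eta_j$ unless $cr_l\le|t|\le r_l$ and the two vectors have the same coarse part. The new pair is still exchangeable given $U_j$. Since the grid is shifted at random, the pair consists of distinct points with probability at least $1-2\eps$.

Given the common coarse part, the pair $(x_j,x_j')$ is exchangeable. Taking its midpoint for $y$, we represent the conditional law of $x_j$ as that of $y+\sigma t\iota_i$. Here $\sigma$ is a symmetric sign independent of $(y,t)$, and
\begin{equation}\label{tsize}
t=0\qquad\text{or}\qquad\frac{c\,e^{-l}}{6LR}\le t\le\frac{e^{-l}}{6LR}.
\end{equation}
Call $l$ \emph{bad} for $\bar\eta_j$ if, for some $i$, the conditional probability that $t=0$ exceeds $1/2$. By Chebyshev's inequality this event has probability at most $4M\eps$.

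Let $\Omega_2$ be the set of $\bar\eta$ such that, for \emph{every} sequence satisfying \eqref{adm}, the level $l_j$ is bad for $\bar\eta_j$ for fewer than $c_1n/2$ indices $j$. The $\bar\eta_j$ are independent, so
\[
\PP(\Omega_2^c)\le e^{Cn}\,2^n\,(4M\eps)^{c_1n/2}\le e^{-n}
\]
for a suitable $\eps$, which does not depend on $n$. This fixes $\eps$ and $c$. The union over all sequences is needed because the actual levels depend on the noise.

Call $\bar\eta$ \emph{good} if $\bar\eta\in\Omega_2$ and $\PP(\Omega_1\,|\,\bar\eta)>0$. The probability that $\bar\eta$ is not good is at most $C/n$.

\smallskip
{\it Step 5: end of the proof.} Fix a good $\bar\eta$, and denote the conditional expectation by $\bar\E$. Choose a point $\eta^0\in\Omega_1$ with this coarse part, and use Steps 2 and 3 for $\eta^0$. Put
\[
h=de^{-\tau n},\qquad W_{ji}=e^{3\tau n}\Pi w_{ji}\quad(j\le m),\qquad\delta=e^{\tau n}\Pi J_{0,n}v,\qquad Z=\sum x_{ji}W_{ji}.
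\]
For $\theta\in Y$ we have $\lan\theta,\delta\ran=\lan\varphi_0,v\ran$ and $\lan\theta,W_{ji}\ran=R\lan\varphi_j,b_{ji}\ran$. So Step 3 applies to every $\theta$ in the set $\Theta$ of Lemma~\ref{l_sum}. As $\bar\eta\in\Omega_2$, at least $c_1n/2$ indices $j$ satisfy \eqref{active} and have a level $l_j$ that is not bad. For each of them there is $i$ with
\[
c_0Re^{l_j}\le|\lan\theta,W_{ji}\ran|\le LRe^{l_j+1}.
\]
In view of \eqref{tsize}, this gives \eqref{bern} with the constant $cc_0/(6L)$. So Lemma~\ref{l_sum} applies to the conditional law of $Z$, and $\|f\|_{L^1}\le C/n$. Clearly also $\int|z||f(z)|\,dz\le e^{Cn}$.

Now expand $S_n$ at the point $(u,\eta^0)$. Let $u_n=S_n(u,\eta)$ and $u_n'=S_n(u',\eta)$. For a vector $\bar u$ that depends only on $\bar\eta$ and $\eta^0$,
\[
u_n=\bar u+Rd\sum x_{ji}w_{ji}+o(d),\qquad u'_n=\bar u+Rd\sum x_{ji}w_{ji}+dJ_{0,n}v+o(d).
\]
The remainders are uniform for a fixed $n$, so they are at most $h/3$ if $d_0$ is small. By \eqref{proj}, the components orthogonal to $Y$ of the sum and of $dJ_{0,n}v$ are at most $nMLe^{-\tau n}h$ and $e^{-3\tau n}h$. Hence for large $n$
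\begin{equation}\label{approx}
\|u_n-\bar u-hZ\|\le h,\qquad\|u_n'-\bar u-h(Z+\delta)\|\le h .
\end{equation}

Let $[g]_\alpha\le1$, and let $G$ be an independent random vector in $Y$ with the density $\Gamma$. Replace $u_n$ and $u_n'$ in the argument of $g$ by $\bar u+h(Z+G)$ and $\bar u+h(Z+\delta+G)$. By \eqref{approx}, each replacement changes the expectation by at most $h^\alpha(1+\E|G|)^\alpha$, which is at most $2h^\alpha$ for large $n$. Using $\int f=0$, H\"older's inequality and $h^\alpha=d^\alpha/16$, we obtain
\begin{align*}
|\bar\E g(u_n')-\bar\E g(u_n)|&\le4h^\alpha+\Big|\int\big(g(\bar u+hz)-g(\bar u)\big)f(z)\,dz\Big|\\
&\le4h^\alpha+h^\alpha\|f\|_{L^1}^{1-\alpha}\Big(\int|z||f(z)|\,dz\Big)^\alpha\le\big(\tfrac14+Cn^{-1/2}\big)d^\alpha .
\end{align*}
In the last step we used that $\alpha\le1/2$ and that $\alpha n$ is a constant. If $\bar\eta$ is not good, we use instead the bound $|g(u_n')-g(u_n)|\le(L^nd)^\alpha\le Cd^\alpha$. Averaging over $\bar\eta$, we arrive at
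\[
|\op_ng(u)-\op_ng(u')|\le\big(\tfrac14+Cn^{-1/2}\big)d^\alpha .
\]
For large $n$ this proves Lemma~\ref{l_main}.\qed

\subsection{Proof of Theorem \ref{t_lip}}
We show that for every $\eps>0$
\begin{equation}\label{DF}
\Lip(\op_1g)\le5\eps\Lip(g)+C_\eps\|g\|_\infty .
\end{equation}
This is a version of the gradient estimate from \cite{HM}. It suffices to consider points $u,u'$ with $d=\|u-u'\|$ small in terms of $\eps$. Put $v=(u'-u)/d$.

By Dini's theorem there is $M$ such that $\E p_{1,M}(u,\eta)\le\eps$ for all $u\in X$. Let $\mathcal Z=\{\sum_{i\le M}t_ie_i:|t_i|\le M\}$. Split $\K$ into finitely many Borel sets $\K_a$ of small diameter, independent of $u$ and $u'$. By \eqref{primal} and the uniform continuity, there are $\zeta_a\in\mathcal Z$ such that
\[
\|D_uS(u,\eta)v+D_\eta S(u,\eta)\zeta_a\|\le p_{1,M}(u,\eta)+2\eps\qquad\forall\,\eta\in\K_a .
\]
So $\|S(u',\eta+d\zeta_a)-S(u,\eta)\|\le d(p_{1,M}(u,\eta)+3\eps)$ for small $d$. Let $G(\eta)=g(S(u',\eta))$, and let $\ell_a$ be the restriction of $\ell$ to $\K_a$. Then
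\[
|\op_1g(u)-\op_1g(u')|\le4\eps d\Lip(g)+\sum_a\Big|\int\big(G(\eta+d\zeta_a)-G(\eta)\big)\,\ell_a(d\eta)\Big| .
\]
In a fixed neighbourhood of $\K$ the integrands are bounded by $C_Md\Lip(g)$.

Each $\ell_a$ is continuous along the $e_i$. To see this, approximate the indicator of $\K_a$ in $L^1(\ell)$ by bounded Lipschitz functions. Convolve $\ell_a$ with a smooth probability density of small support in the span of $e_1,\dots,e_M$. We get measures $\tilde\ell_a$, supported in that neighbourhood of $\K$, such that
\[
\sum_a\|\ell_a-\tilde\ell_a\|_{var}\le\eps/C_M,\qquad\|\tilde\ell_a(\cdot-d\zeta)-\tilde\ell_a\|_{var}\le C_\eps d\quad\forall\,\zeta\in\mathcal Z .
\]
So the sum of the integrals is at most $\eps d\Lip(g)+C_\eps d\|g\|_\infty$, and \eqref{DF} follows.

A bounded sequence of Lipschitz functions on $X$ has a uniformly convergent subsequence. By \eqref{DF}, its image under $\op_1$ is a Cauchy sequence in the Lipschitz norm. So $\op_1$ is compact. If (H2) holds, then Theorem~\ref{t_main} applies. Using \eqref{DF} with $\eps=1/10$ for the function $\op_kg-\lan g,\mu\ran$, we get
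\[
\Lip(\op_{k+1}g)\le\tfrac12\Lip(\op_kg)+C\kappa^k\|g\|_1 .
\]
Iteration gives \eqref{gap} with $\alpha=1$.\qed

\section{Applications}

\subsection{Equations with Haar noises}
Theorem 1.1 of \cite{KNS2} concerns a system in a compact invariant set $X$. It assumes a) and b), analyticity in $\eta$, almost sure density of the image of $D_\eta S(u,\eta)$ for every $u$, and the following property: for some $\hat u$ and any $\eps>0$ there is $m$ such that every point of $X$ can be steered into the $\eps$-neighbourhood of $\hat u$ in $m$ steps. These assumptions imply (A1), (H1), (H2) and (H3$'$). So \emph{the convergence in that theorem is exponential.} In particular this holds on the invariant set $X$ for the equations
\[
\partial_tu-\nu\Delta u+f(u)=h(x)+\eta(t,x)
\]
with several equilibria and a degenerate Haar noise, which are studied there.

For the 2D Navier--Stokes system on the torus with a Haar noise in all modes, it is checked in \cite[Section 2.2]{KZ} that the time-one map satisfies a), c) and d) in the space $H^1$. That verification does not use the densities. So \eqref{global} holds when the Haar coefficients have arbitrary diffuse laws on $[-1,1]$ with $0$ in their supports.

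\subsection{The 2D Navier--Stokes system with degenerate kicks}
Let $H$ be the space of divergence-free $L^2$ vector fields with zero mean on $\T^2=\R^2/2\pi\Z^2$. In this subsection $\|u\|_1=\|\nabla u\|_{L^2}$. Let $B(u,v)$ be the Leray projection of $(u\cdot\nabla)v$, and put $Q(u,v)=B(u,v)+B(v,u)$. Let $e_1,\dots,e_4$ be the fields
\[
l^\perp\cos(l\cdot x),\qquad l^\perp\sin(l\cdot x),\qquad l\in\{(1,0),(1,1)\},
\]
and let $E$ be their span. Consider the equation
\begin{equation}\label{NS}
\partial_tu-\nu\Delta u+B(u,u)=\sum_{k\ge1}\eta_k\,\delta(t-k/N),\qquad\eta_k=N^{-1/2}\sum_{i=1}^4b_i\xi_{ik}e_i .
\end{equation}
Here $b_i\ne0$, and the $\xi_{ik}$ are bounded i.i.d.\ variables with zero mean and unit variance. Their law is diffuse, and its support contains $0$. For example, it may be uniform. The mean energy input per unit time does not depend on $N$.

\begin{thm}\label{t_kick}
For any $\nu>0$, any $b_i$ and any law as above, there is $N_0$ with the following property. If $N\ge N_0$, then the chain $u_k=u(k/N)$ defined by \eqref{NS} has a unique stationary measure in $H$, and \eqref{global} holds.
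\end{thm}

\begin{proof}
We have $S(u,\eta)=\Phi_{1/N}(u)+\eta$, where $\Phi_t$ is the free flow. We use the following standard facts, see \cite[Chapter 2]{KS}. For $t>0$ the map $\Phi_t$ is smooth in $H$ and takes bounded sets to sets bounded in $H^1$. Moreover,
\[
\|\Phi_tu\|\le e^{-\nu t}\|u\|,\qquad\|\Phi_tu\|_1\le e^{-\nu t}\|u\|_1 .
\]
So Corollary~\ref{c_main} applies once (H3) is verified, and $X$ is bounded in $H^1$. We verify (H3) with $n=N$, that is, on the time interval $[0,1]$.

For a bounded function $\zeta:[0,1]\to E$ let $u=z+\zeta$, where
\[
\partial_tz-\nu\Delta(z+\zeta)+B(z+\zeta,z+\zeta)=0,\qquad z(0)=u_0 .
\]
Equation \eqref{NS} corresponds to $\zeta=\zeta_N(t)=\sum_{k\le Nt}\eta_k$. Let $J_{s,t}$ be the resolving operators of the linearised equation $\partial_tv-\nu\Delta v+Q(u,v)=0$. In the definition of $q_N$ we then have $J=J_{0,1}$ and $w_{ki}=J_{k/N,1}e_i$.

The operator $J_{0,1}$ is compact, and $J_{s,1}$ is strongly continuous in $s$. By the usual energy estimates, the solution $u\in L^\infty(0,1;H)\cap L^2(0,1;H^1)$ depends continuously on $(u_0,\zeta)\in H\times L^\infty(0,1;E)$. The same is true of $J_{s,1}$ in the operator norm, uniformly in $s$. Finally,
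\begin{equation}\label{Jbound}
\log\|J_{0,1}\|\le C\nu^{-1}\int_0^1\|u(t)\|_1^2\,dt .
\end{equation}

{\it Step 1: bounds uniform in $N$.} Let $\D(u_0)=\mu$ be a stationary measure on $X$. The kicks have zero mean, so
\[
\E\|u_0\|_1^2=\E\|u_1\|_1^2\le e^{-2\nu/N}\,\E\|u_0\|_1^2+C/N .
\]
Hence $\E\|u(t)\|_1^2\le C_*$ for all $t$, where $C_*$ depends neither on $N$ nor on $\mu$. By \eqref{Jbound}, $\int\E\log^+q_N\,d\mu\le C_*'$, with a constant of the same kind. The set $\mathcal B=\{\|u\|_1^2\le2C_*\}$ is compact in $H$, and $\mu(\mathcal B)\ge1/2$.

Fix $\eps\in(0,1)$ with $C_*'+\frac14\log\eps<0$. Then (H3) will follow if we show that, for all large $N$,
\begin{equation}\label{goal}
\PP\big(q_N(u_0,\eta)\le\eps\big)\ge\tfrac12\qquad\forall\,u_0\in\mathcal B .
\end{equation}

{\it Step 2: the white noise limit.} Let $u_0\in\mathcal B$ and $\zeta=\sum b_i\beta_ie_i$, where the $\beta_i$ are independent Brownian motions. Then almost surely the vectors $J_{s,1}e_i$, $0<s<1$, span a dense subspace of $H$. This is due to Mattingly and Pardoux \cite{MP}; we recall the argument.

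Let $\varphi$ be orthogonal to these vectors, and put $w(s)=J_{s,1}^*\varphi$. Suppose that $\lan w,\psi\ran\equiv0$ for a trigonometric polynomial $\psi\in H$. Differentiating in $s$, we get
\[
\sum_ib_i\beta_i(s)a_i(s)=\lan w,\nu\Delta\psi-Q(z,\psi)\ran,\qquad a_i=\lan w,Q(e_i,\psi)\ran .
\]
For $s>0$ the function $z$ is $C^1$-smooth in $s$ with values in any Sobolev space. So the $a_i$ and the right-hand side are $C^1$-smooth on $(0,1)$. Outside a null set that does not depend on $\varphi$, the quadratic variation of the left-hand side along dyadic partitions is $\int\sum b_i^2a_i^2\,ds$. It must vanish, so $\lan w,Q(e_i,\psi)\ran\equiv0$ for all $i$. The smallest linear space that contains $E$ and is invariant under the maps $Q(e_i,\cdot)$ contains all Fourier modes \cite[Section 4]{HM}. Hence $w\equiv0$ and $\varphi=0$.

{\it Step 3: proof of \eqref{goal}.} Suppose that \eqref{goal} fails at points $u_0^N\in\mathcal B$ for a sequence $N\to\infty$. We may assume that $u_0^N\to u_0\in\mathcal B$ in $H$. By the theorems of Donsker and Skorokhod, we may also assume that almost surely $\zeta_N$ converges uniformly to the process $\zeta$ of Step 2.

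Fix a typical realisation. Since $J_{0,1}$ is compact, Step 2 gives finitely many times $s_l\in(0,1)$ and a number $M$ with the following property. Each vector $J_{0,1}v$, $\|v\|\le1$, is within $\eps/2$ of a combination of the $J_{s_l,1}e_i$ with coefficients bounded by $M$. By the continuity properties listed above, for large $N$ the same holds for the kicked equation, with $\eps$ in place of $\eps/2$ and $\lceil Ns_l\rceil/N$ in place of $s_l$.

By \eqref{primal}, almost surely $q_N(u_0^N,\eta)\le\eps$ for all large $N$ in the sequence. So the probability in \eqref{goal} tends to $1$, a contradiction.
\end{proof}

\subsection{Appendix: two counterexamples}

\begin{example}[Dense image for one value of the noise is not enough]
Let $H=E=l^2$, with coordinates indexed by $n\ge0$. Let $\eta=\sum2^{-n}\xi_ne_n$, where the $\xi_n$ are independent and have the density $(1-|r|)_+$. Put
\[
\chi(s)=\exp\big(-[(|s|-1)(2-|s|)]^{-1/2}\big)\quad\text{for }1<|s|<2,
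\]
and $\chi(s)=0$ otherwise. Take $\psi\in C_0^\infty(-1,1)$ with $\psi(0)=1$. For $n\ge1$ set $\chi_n(s)=2^{-n^2}\chi(2^ns)$ and $\psi_n(s)=2^{-n^2}\psi(2^ns)$. With a parameter $\Lambda>0$, let
\[
y(u)=\sum_{n\ge1}\chi_n(u^0)u^n,\qquad g(y)=\frac{\Lambda y}{\sqrt{1+y^2}},
\]
where upper indices denote coordinates. Define $S$ by
\[
S^0(u,\eta)=\eta^0,\qquad S^n(u,\eta)=\chi_n(\eta^0)\,g(y(u))+\psi_n(\eta^0)\,\eta^n,\quad n\ge1 .
\]
This is a $C^\infty$-smooth map to the space $\{\sum(1+n^2)(u^n)^2<\infty\}$, and its derivatives are bounded on bounded sets. It is bounded on $H\times\K$, and $S(u,0)=0$. So a), b) and c) hold. For \emph{every} $u$ the operator $D_\eta S(u,0)$ is diagonal with non-zero entries, so it has dense image.

Since $\chi_n\psi_n\equiv0$, the variables $y_k=y(u_k)$ satisfy
\[
y_k=a_k\,g(y_{k-1}),\qquad a_k=\sum_n\chi_n(\eta_k^0)^2 .
\]
The $a_k$ are i.i.d. We have $\E|\log a_k|<\infty$, because $\log\chi$ is integrable on $(1,2)$ and $\sum n^22^{-n}<\infty$. Let $\Lambda_0=\exp(-\E\log a_1)$ and $\Lambda>\Lambda_0$. If $y_0=0$, then $y_k\equiv0$. If $y_0\ne0$, then
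\[
y_k^{-2}=(\Lambda a_k)^{-2}(1+y_{k-1}^{-2}).
\]
So $y_k^{-2}$ converges in law to the almost surely finite sum $\sum_{k\ge1}\prod_{j\le k}(\Lambda a_j)^{-2}$. By the Bogolyubov--Krylov argument there are two different stationary measures, one with $y=0$ and one with $y\neq0$ almost surely.

On the other hand, $S$ depends on $u$ only through $y(u)$, and $|g'|\le\Lambda$. Hence on $X$
\[
\E\log q_n\le\E\log\|D_uS_n\|\le C+n\log(\Lambda/\Lambda_0).
\]
Taking $\Lambda$ close to $\Lambda_0$, we see that Theorem~\ref{t_main} becomes false if the integral in (H3) is only required to be less than $\eps n$, for any fixed $\eps>0$.
\end{example}

\begin{example}[A non-atomic noise with full support is not enough]
Let $H=\mathbb C$, $X=\{1\le|u|\le2\}$ and $\eta=(\xi,\xi')\in[0,1]^2$. Put
\[
S(u,\eta)=(1+\xi')\,(u/|u|)^2\,e^{2\pi i\xi}.
\]
The operator $D_\eta S$ is invertible everywhere, and any point of $X$ is reached from any other in one step. Let $\xi'$ be uniform and independent of $\xi=\sum_{m\ge1}a_m2^{-m}$. Here the digits $a_m\in\{0,1\}$ are independent, and $\PP(a_m=1)=p_m=1/(m+2)$. The law of $\xi$ has no atoms, and its support is $[0,1]$. So (A1), (H2) and (H3$'$) hold, with the two coordinate vectors as $e_1,e_2$.

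For $g(u)=u/|u|$ we have $\op_kg(u)=g(u)^{2^k}\prod_{j<k}\E e^{2\pi i2^j\xi}$, and
\[
|\E e^{2\pi i2^j\xi}|=\prod_{m>j}\big|1-p_m+p_me^{2\pi i2^{j-m}}\big|\ge e^{-Cp_{j+1}}.
\]
Therefore $|\op_kg(1)-\op_kg(e^{2\pi i/3})|\ge k^{-C}$ for $k\ge2$, and the chain is not exponentially mixing. If instead $p_m=(m+2)^{-2}$, then the support is the same, the law has atoms, and this difference does not even tend to zero. So (H1) cannot be dropped.
\end{example}

\end{document}
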